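\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=2cm]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\sign}{\operatorname{sign}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\epsilon}{\varepsilon}

\title[Planelike Gibbs states for long-range Ising models]{Planelike Gibbs states and absence of roughening\\ for long-range Ising models\\ via Euler-Lagrange inequalities at mesoscopic scales}
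\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Ising model on $\Z^n$ with couplings $|x-y|^{-n-s}$, where $n\geq3$ and $s\in(0,1)$. At every temperature below the critical one, and for every direction, we construct a Gibbs state in which the two phases are separated by a planar interface of bounded width.

In particular, the model has no roughening transition and has a continuum of extremal Gibbs states, already in dimension three.

We show that typical configurations are non-local almost minimal sets. They satisfy Euler-Lagrange inequalities for a truncated curvature, which carry flatness from the macroscopic scale down to a bounded scale. The FKG inequality then bounds the displacement of the interface at each scale by a summable quantity.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction and main results}

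In \cite{DSVV26}, Dipierro, Savin, Valdinoci and Villa study sets that minimize the fractional perimeter up to a remainder. Such sets solve no equation. Their key observation is that a calibration still controls the non-local mean curvature once the smallest scales are removed from the kernel, and that this suffices for an improvement of flatness.

Here we apply this idea to the \emph{roughening problem} for the long-range Ising model: does the interface between the two phases remain localized in the whole ordered regime, and does this depend on its direction? Thermal noise and the lattice will play the role of the remainder.
\medskip

Throughout, $n\geq3$, $s\in(0,1)$ and $\beta>0$. We set $J(x):=\beta|x|^{-n-s}$ for $x\ne0$, and $J(0):=0$. A \emph{Gibbs measure with field $h$} is a probability measure on $\{-1,1\}^{\Z^n}$ whose conditional law in each finite set $\Lambda$, given the other spins, is proportional to
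$$\exp\Big(\sum_{\{x,y\}\cap\Lambda\neq\varnothing}J(x-y)\sigma_x\sigma_y+\sum_{x\in\Lambda}h(x)\sigma_x\Big).$$
If no field is mentioned, then $h=0$. We write $\mu(f)$ for expectations. The maximal and minimal Gibbs measures $\mu^\pm$ are translation invariant and ergodic. Our standing assumption is
$$m_*:=\mu^+(\sigma_0)>0,$$
which holds for every $\beta$ larger than the critical value $\beta_c$. We refer to \cite{FV17,Geo11} for the general theory, for the Griffiths and FKG inequalities, and for the Lee-Yang theorem.

\subsection{Planelike Gibbs states}

At zero temperature, ground states whose interface stays at bounded distance from any prescribed hyperplane were constructed by Caffarelli and de la Llave \cite{CdlL05} for finite-range couplings, and by Cozzi, Dipierro and Valdinoci \cite{CDV17} for long-range ones. See \cite{DSaV26} for recent work on long-range ground states.

At positive temperature, the translation invariant Gibbs measures are the mixtures of $\mu^\pm$, by a theorem of Raoufi \cite{Rao20}. Much less is known about the others, since thermal fluctuations can push an interface to infinity in the thermodynamic limit. Our main result produces localized interfaces in all directions and at all subcritical temperatures.

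\begin{theorem}\label{th:main}
For every unit vector $\nu\in\R^n$ there exists a Gibbs measure $\mu_\nu$ with the following properties.
\begin{enumerate}[(i)]
\item If $k\in\Z^n$ and $k\cdot\nu\geq0$, the law of $(\sigma_{x+k})_x$ under $\mu_\nu$ stochastically dominates $\mu_\nu$.
\item For every $\epsilon>0$ there exists $W\geq1$, depending only on $n$, $s$, $\beta$ and $\epsilon$, such that
$$\pm\mu_\nu(\sigma_x)\geq m_*-\epsilon\qquad\text{whenever }\pm x\cdot\nu\geq W.$$
\end{enumerate}
\end{theorem}

From now on we regard $\sigma$ as a function on $\R^n$, equal to $\sigma_x$ on $x+[0,1)^n$.

\begin{cor}\label{cor:extremal}
There is a sequence $R_j\to+\infty$ such that, for every unit vector $\nu$, some extremal Gibbs measure satisfies
$$\sigma(R_jx)\overset{*}{\rightharpoonup}m_*\sign(x\cdot\nu)\quad\text{in }L^\infty(\R^n),\text{ almost surely}.$$
Hence there is a continuum of extremal Gibbs measures which are not translation invariant, and no two of which are translates of each other.
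\end{cor}

\subsection{Absence of a roughening transition}

Let $\mu^{\rm Dob}_\Lambda$ be the Gibbs distribution in a finite set $\Lambda$ with boundary condition $+1$ on $\{x_n\geq1\}$ and $-1$ on $\{x_n\leq0\}$. One speaks of a roughening transition if, for some $\beta>\beta_c$, these measures become translation invariant as $\Lambda$ increases to $\Z^n$ along cubes.

Dobrushin \cite{Dob72} proved that this does not happen at low temperature in the nearest-neighbor model with $n\geq3$. The argument of van Beijeren \cite{vB75}, which extends to long-range couplings (see \cite{BLPO79,CELR18}), applies when a single $(n-1)$-dimensional layer is already ordered. It therefore does not reach $\beta_c$, and it relies on a reflection symmetry that general directions lack. Very recently, Jiang and Lang \cite{JL26} excluded roughening for the nearest-neighbor model with $n\geq4$, whereas for $n=3$ that model is expected to roughen. Related questions for height functions are studied in \cite{Gar23} (long-range interactions) and in \cite{AGP26} (sloped surfaces). To our knowledge, for the present model both the range of $\beta$ close to $\beta_c$ and the case of general directions were open.

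\begin{theorem}\label{th:rough}
Let $\epsilon$ and $W$ be as in Theorem~\ref{th:main}. For every finite $\Lambda\subseteq\Z^n$ that is symmetric with respect to $\{x_n=1/2\}$,
$$\pm\mu^{\rm Dob}_\Lambda(\sigma_x)\geq m_*-\epsilon\qquad\text{whenever }\pm x_n\geq W.$$
In particular, no limit of these measures is translation invariant.
\end{theorem}

\begin{rem}
The condition $n\geq3$ is sharp: by \cite{CELR18} there are no Dobrushin states for $n=2$. We make no claim for $s\geq1$, and we do not claim that $\mu_\nu$ itself is extremal.
\end{rem}

\subsection{Large-scale regularity of interfaces}

We write $H_\nu:=\{x\cdot\nu>0\}$. For $E\subseteq\R^n$, we set
$$d_{p,\rho}(\sigma,E):=\rho^{-n}\sup\left\{\Big|\int_G\big(\sigma-m_*(\chi_E-\chi_{E^c})\big)\Big|\ :\ G\subseteq B_\rho(p)\text{ convex}\right\}.$$

\begin{definition}
We say that $\sigma$ is \emph{$a$-flat in $B_\rho(p)$ in direction $\nu$} if $d_{p,\rho}(\sigma,p+H_\nu)\leq a$. A field $h$ is \emph{$M$-admissible} if $|h(x)|\leq M^{-2}(1+|x|)$ for all $x$.
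\end{definition}

The geometric core of the paper is that flatness at one scale persists at all smaller scales, down to a constant.

\begin{theorem}\label{th:reg}
For every $\delta>0$ there exist $a_0>0$ and $\rho_*\geq1$, depending only on $n$, $s$, $\beta$ and $\delta$, with the following property. Let $M\geq\rho_*$ and let $\mu$ be a Gibbs measure with an $M$-admissible field. Let $p_0\in\Z^n\cap B_{M/2}$ and let $\nu$ be a unit vector with $\nu_n\geq n^{-1/2}$.

Then the following holds outside an event of probability at most $\delta$. If $\sigma$ is $a_0$-flat in $B_M(p_0)$ in direction $\nu$, there exists $p\in p_0+\Z e_n$, with $|p-p_0|\leq\delta M$, such that $\sigma$ is $\delta$-flat in $B_\rho(p)$ in direction $\nu$ for all $\rho\in[\rho_*,M/8]$.
\end{theorem}

The proofs are organized as follows. In Section~\ref{sec:am} we show that a typical configuration is close to an almost minimal set, with errors that are negative powers of the scale. We use a coarse-graining in the spirit of Lebowitz and Penrose \cite{LP66}, made quantitative at all temperatures by the Lee-Yang theorem.

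In Sections~\ref{sec:flat} and~\ref{sec:reg} we prove Theorem~\ref{th:reg}. The improvement of flatness for the fractional perimeter goes back to \cite{CRS10}, and to \cite{CG10} for almost minimizers. See also \cite{DS20} for a viscosity approach to almost minimizers. Our sets can only be compared with competitors obtained by adding or removing a set of controlled classical perimeter, and the remainder does not vanish at small scales. The method of \cite{DSVV26} suits this situation, because it only uses explicit barriers and a truncated curvature.

The point $p$ in Theorem~\ref{th:reg} is random, so flatness alone does not give localization. In Section~\ref{sec:loc} we locate the interface by noisy measurements at decreasing scales, and show that these measurements hardly change the expected spins. Gaussian measurements of this kind are the basis of stochastic localization \cite{Eld20,EM22}. We combine them with Newman's covariance inequality \cite{New80}. Section~\ref{sec:end} concludes the proofs.

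Constants $c,C>0$ depend only on $n$, $s$ and $\beta$, unless a subscript indicates otherwise. For a finite set of sites $Q$, we write $S_Q:=\sum_{x\in Q}\sigma_x$ and $u_Q:=S_Q/|Q|$.

\section{Almost minimality of typical configurations}\label{sec:am}

For $t>0$, let $k_t(z):=|z|^{-n-s}\chi_{\{|z|>t\}}$ and
$$L_t(A,A'):=\iint_{A\times A'}k_t(x-y)\,dx\,dy,\qquad \Per_s^t(E,\Omega):=L_t(E\cap\Omega,E^c)+L_t(E\setminus\Omega,\Omega\setminus E).$$
The classical perimeter in $\R^n$ is denoted by $\Per$.

\begin{definition}\label{def:am}
Let $\epsilon\in(0,1]$. A set $E$ is \emph{$\epsilon$-almost minimal} in a ball $B$ if there is $t\in(0,\epsilon]$ such that
$$\Per^t_s(E,B)\leq\Per_s^t(F,B)+\epsilon\,(1+\Per(D))$$
for every $D\subseteq B$ of finite perimeter, both for $F=E\cup D$ and for $F=E\setminus D$.
\end{definition}

This notion is invariant under passing to the complement. Dilating $E$ and $B$ by a factor $1/\rho\geq1$ replaces $\epsilon$ with $\epsilon\rho^{-n}$.

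\begin{prop}[Almost minimality]\label{prop:am}
There exist $\gamma\in(0,1)$ and $\bar\rho\geq1$ with the following property. Let $\bar\rho\leq\rho\leq M$ and $p\in\Z^n\cap B_M$, and let $\mu$ be a Gibbs measure with an $M$-admissible field. Let $\mathcal A(p,\rho)$ be the event that some set $E$, which is $\rho^{-\gamma}$-almost minimal in $B_1$, satisfies $d_{p,\rho}(\sigma,p+\rho E)\leq\rho^{-\gamma}$.

Then, given the spins outside $B_{\rho^2}(p)$, the event $\mathcal A(p,\rho)$ has probability at least $1-e^{-\rho}$.
\end{prop}

\subsection{The coarse-grained energy}

Let $R$ be a large power of $2$ and $Q_R:=[-R,R)^n$. Set
$$j_0:=\frac4{s(1-s)}\geq16,\qquad t:=R^{-\frac{1-s}{j_0+2}},$$
and let $r$ and $b$ be the largest powers of $2$ not exceeding $t^{j_0}R$ and $t^2R$, respectively. Then
\begin{equation}\label{eq:scales}
(r/R)^s\leq Ct^4\qquad\text{and}\qquad \frac{r^{1-s}}b+\frac1r\leq Ct^2R^{-s}.
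\end{equation}
We call \emph{cells} the dyadic cubes of side $r$, and \emph{blocks} those of side $b$. Let $u$ be the function equal to $u_B$ on each cell $B$.

For $x,y$ in distinct cells $B,B'$, let $K(x,y)$ be the smallest coupling between a site of $B$ and a site of $B'$. Set $K(x,y):=0$ within a cell. Then $J_0(x,y):=J(x-y)-K(x,y)$ satisfies, at distinct sites,
\begin{equation}\label{eq:J0}
0\leq J_0(x,y)\leq C|x-y|^{-n-s}\min\{1,r/|x-y|\},
\end{equation}
and the same bound holds for $|J_0(x,y)|$ at all distinct points of $\R^n$. The number $\alpha:=r^n\sum_yK(x,y)$ does not depend on $x$ and is comparable to $r^{n-s}$. For a finite union of blocks $D$, we put
$$\En_D(u):=\frac14\iint_{\R^{2n}\setminus(D^c\times D^c)}K(x,y)\,(u(x)-u(y))^2\,dx\,dy.$$
Expanding the square, we see that, up to a term depending only on the spins outside $D$,
\begin{equation}\label{eq:split}
\sum_{\{x,y\}\cap D\ne\varnothing}K(x,y)\sigma_x\sigma_y=\frac\alpha2\sum_{B\subseteq D}u_B^2-\En_D(u).
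\end{equation}

On a single block, let $\mathcal H_0(\sigma):=\sum_{\{x,y\}}\sum_{k\in b\Z^n}J_0(x,y+k)\sigma_x\sigma_y$. Let $\pi$ be the probability measure proportional to $\exp(\mathcal H_0+\frac\alpha2\sum_Bu_B^2)$, and let $N:=(b/r)^n$ be the number of cells in the block. The next result is proved in Appendix~\ref{app:LY}.

\begin{lemma}\label{lem:LY}
There exists $m=m_R\in[0,1]$ such that
$$\pi\Big(\exp\Big(c\alpha\sum_B(u_B^2-m^2)^2\Big)\Big)\leq(C\alpha)^N\quad\text{and}\quad
\pi\Big(\sum_B(u_B\mp m)^2\leq \frac{CN\log\alpha}{\alpha}\Big)\geq(C\alpha)^{-N}.$$
\end{lemma}

\begin{lemma}\label{lem:energy}
Let $\mu$ be a Gibbs measure with $|h|\leq R^{-s}$ in $Q_R$. Given the spins outside $Q_R$, the following holds with probability at least $1-e^{-R}$. For every union of blocks $D\subseteq Q_R$ and both signs,
\begin{equation}\label{eq:energy}
\En_D(u)+c\alpha\sum_{B\subseteq D}(u_B^2-m^2)^2\leq\En_D(u^\pm)+CR^{-s}|D|+Ct^2R^{n-s},
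\end{equation}
where $u^\pm$ equals $\pm m$ in $D$ and $u$ elsewhere.
\end{lemma}

\begin{proof}
Fix $D$, the sign, and the spins outside $D$. By \eqref{eq:J0}, the couplings $J_0$ between a block and its complement add up to at most $Cb^{n-1}r^{1-s}$. By \eqref{eq:split}, the law of the spins in $D$ is therefore proportional to $e^{\Delta-\En_D(u)}$ times the product of the measures $\pi$ over the blocks, where
$$|\Delta|\leq C|D|\big(r^{1-s}/b+R^{-s}\big).$$
To bound the normalization from below, we restrict each block to the second event in Lemma~\ref{lem:LY}. This costs a factor $(C\alpha)^{-|D|/r^n}\geq e^{-C|D|/r}$, and on that event
$$|\En_D(u)-\En_D(u^\pm)|\leq C\alpha\sum_{B\subseteq D}|u_B\mp m|\leq C|D|r^{-n}\sqrt{\alpha\log\alpha}\leq C|D|/r.$$
The first bound in Lemma~\ref{lem:LY} and \eqref{eq:scales} now show that the exponential of the left-hand side of \eqref{eq:energy} has conditional expectation at most the exponential of the right-hand side. After increasing $C$, Markov's inequality shows that \eqref{eq:energy} fails with probability at most $\exp(-t^2R^{n-s})\leq\exp(-R^{n-1})$. There are at most $\exp(Ct^{-2n})\leq\exp(CR^{n/9})$ choices of $D$, so a union bound concludes the proof.
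\end{proof}

For $D=Q_R$ we have $\En_D(u^+)\leq CR^{n-s}$. Thus, on the event in Lemma~\ref{lem:energy},
\begin{equation}\label{eq:apriori}
\En_{Q_R}(u)\leq CR^{n-s}\qquad\text{and}\qquad R^{-n}\int_{Q_R}(u^2-m^2)^2\leq C(r/R)^s\leq Ct^4.
\end{equation}

\begin{lemma}\label{lem:phases}
Let $\mu$ be as in Lemma~\ref{lem:energy}, and let $\ell\in[r,R]$ be a power of $2$. The average of $\mu\big(\big||u_Q|-m_R\big|\big)$ over the dyadic cubes $Q\subseteq Q_R$ of side $\ell$ is at most $C(\ell/R)^{s/4}$. Moreover, $|m_R-m_*|\leq Ct^{s/2}$.
\end{lemma}

\begin{proof}
We have $K\geq c\ell^{-n-s}$ between distinct cells of the same $Q$. Hence
$$\sum_Q\int_Q(u-u_Q)^2\leq C\ell^s\En_{Q_R}(u).$$
The first claim follows from \eqref{eq:apriori} and the inequality $(|u|-m)^4\leq(u^2-m^2)^2$.

Apply it to $\mu^+$ at the scales $R$ and $2R$, both times with $\ell$ equal to the block size $b$ of the scale $R$. We find that $m_R$ and $m_{2R}$ lie within $Ct^{s/2}$ of $\mu^+(|u_Q|)$. By the ergodic theorem, the latter tends to $m_*$ as $R\to+\infty$. Summing the differences $|m_{2^{i+1}R}-m_{2^iR}|$ gives the second claim.
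\end{proof}

\subsection{Proof of almost minimality (Proposition~\ref{prop:am})}

Let $R$ be the smallest power of $2$ with $Rt^{(1-s)/n}\geq\rho$. Then $\varrho:=\rho/R$ is comparable to $t^{(1-s)/n}$, and $\rho\geq cR^{1-(1-s)/54}$. It follows that $R^{1+s}\leq C\rho^{2-c}$. For large $\bar\rho$, we thus have $p+Q_R\subseteq B_{\rho^2}(p)$, and $|h|\leq CM^{-2}(M+R)\leq R^{-s}$ in $p+Q_R$.

We translate $p$ to the origin, work on the event in Lemma~\ref{lem:energy}, and divide all lengths by $R$. Let $E:=\{u>0\}$. Since $m\geq m_*/2$ by Lemma~\ref{lem:phases}, estimate \eqref{eq:apriori} gives
\begin{equation}\label{eq:L1}
\int_{Q_1}|u-m(\chi_E-\chi_{E^c})|\leq Ct^2.
\end{equation}

Let $D\subseteq B_{1/4}$ have finite perimeter. Let $D'\subseteq B_{1/2}$ be the union of the blocks in which $D$ has density larger than $1/2$. The relative isoperimetric inequality, in single blocks and in pairs of adjacent blocks, yields
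$$|D'|\leq2|D|,\qquad|D\Delta D'|\leq Ct^2\Per(D),\qquad\Per(D')\leq C\Per(D).$$
We use \eqref{eq:energy} for $D'$ and $u^+$, divided by $R^{n-s}$. On the left we discard the pairs with $|x-y|\leq t$. On the right these pairs contribute at most $Ct^{1-s}\Per(D')$, because $u^+$ is constant in $D'$.

For the other pairs, we replace $K$ with $\beta|x-y|^{-n-s}$ and $u$ with $m(\chi_E-\chi_{E^c})$. By \eqref{eq:J0} and \eqref{eq:L1}, the error is at most $Ct^{2-s}+C|D'|$, where the last term accounts for the pairs with one point outside $Q_1$. The two energies become $2\beta m^2\Per^t_s(E,D')$ and $2\beta m^2\Per_s^t(E\cup D',D')$. Finally, replacing $E\cup D'$ with $E\cup D$ costs at most $Ct^{-s}|D\Delta D'|$. Hence
$$\Per_s^t(E,B_{1/2})\leq\Per_s^t(E\cup D,B_{1/2})+C|D|+Ct^{1-s}(1+\Per(D)).$$
Using $u^-$, we get the same inequality for $E\setminus D$.

We restrict to $D\subseteq B_\varrho$ and rescale. Since $t^{1-s}\varrho^{s-n}\leq C\varrho^s$ and $t/\varrho\leq C\varrho^s$, the set $E/\varrho$ is $C\varrho^s$-almost minimal in $B_1$. Moreover, the cells meeting the boundary of a convex subset of $B_\varrho$ occupy a fraction at most $Cr/\rho$ of the volume of that ball. So, in the original variables,
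$$d_{p,\rho}(\sigma,p+RE)\leq C\big(r/\rho+t^2\varrho^{-n}+|m-m_*|\big)\leq C\varrho^s.$$
As $\varrho$ is comparable to a negative power of $\rho$, the proof is complete.\qed

\section{Improvement of flatness}\label{sec:flat}

This section is deterministic. Its goal is the following decay estimate.

\begin{prop}[Decay of flatness]\label{prop:decay}
There exist $\kappa\in(0,\frac1{2n}]$ and $\bar a>0$ with the following property. Let $0<\epsilon\leq a\leq\bar a$, and let $E$ be $\epsilon$-almost minimal in $B_1$. Assume that $|(E\Delta H_\omega)\cap B_1|\leq a$ for a unit vector $\omega$ with $\omega_n\geq\frac1{2\sqrt n}$.

Then there is $q\in\R e_n$, with $|q|\leq Ca^\kappa$, such that for every $\rho\in[\epsilon^\kappa,1/2]$ some unit vector $\omega'$ satisfies
$$|\omega'-\omega|\leq Ca^\kappa\qquad\text{and}\qquad|(E\Delta(q+H_{\omega'}))\cap B_\rho(q)|\leq Ca^\kappa\rho^{n+\kappa}.$$
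\end{prop}

\subsection{Density estimates}

We first adapt the density estimate of \cite{CRS10}.

\begin{lemma}\label{lem:density}
There is $c_0\in(0,|B_1|/2)$ with the following property. If $E$ is $\epsilon$-almost minimal in $B_w$, with $w\leq1$, and $|B_w\setminus E|\leq c_0w^n$, then $|B_{w/2}\setminus E|\leq C\epsilon$.
\end{lemma}

\begin{proof}
Let $A_\rho:=B_\rho\setminus E$, and suppose that $|A_{w/2}|>C_1\epsilon$ with $C_1$ large. For $\rho\in[w/2,w]$, comparison with $E\cup B_\rho$ gives
$$L_t(A_\rho,A_\rho^c)\leq2L_t(A_\rho,B_\rho^c)+C\epsilon.$$
By rearrangement, the left-hand side is at least $c|A_\rho|(t^n+|A_\rho|)^{-s/n}$. Since $t^n\leq\epsilon\leq|A_\rho|/C_1$, we can absorb the remainder and obtain
$$|A_\rho|^{1-s/n}\leq C\int_{A_\rho}(\rho-|x|)^{-s}\,dx.$$
Let $\rho_k:=(1+2^{-k})w/2$ and $v_k:=w^{-n}|A_{\rho_k}|$. Integrating over $\rho\in(\rho_{k+1},\rho_k)$, we get $v_{k+1}^{1-s/n}\leq C2^kv_k$. If $c_0$ is small, this forces $v_k\to0$, which contradicts $|A_{w/2}|>0$.
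\end{proof}

Given $w>0$, we call a point $x$ \emph{inner} if $|B_w(x)\setminus E|\leq c_0w^n$, \emph{outer} if $|B_w(x)\cap E|\leq c_0w^n$, and a \emph{transition point} otherwise. Inner and outer points form disjoint closed sets. When $E$ is dilated we dilate $w$ as well, so that
$$\eta:=\epsilon w^{-n}$$
does not change. If $E$ is $\epsilon$-almost minimal in $B_4$ and $w\leq1$, Lemma~\ref{lem:density} and a covering by $Cw^{-n}$ balls give
\begin{equation}\label{eq:noise}
|\{x\in B_3\setminus E:\ x\text{ is inner}\}|+|\{x\in B_3\cap E:\ x\text{ is outer}\}|\leq C\eta.
\end{equation}

\subsection{Euler-Lagrange inequalities}

As in \cite{DSVV26}, we consider the truncated curvature
$$H^t_s[E](x):=\int_{\R^n}(\chi_E-\chi_{E^c})(y)\,k_t(x-y)\,dy.$$
The next lemma is an integrated form of the inequality in \cite[Section~3.1]{DSVV26}. For the underlying calibration, see also \cite{CMP15,Cab20}.

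\begin{lemma}\label{lem:EL}
Let $E$, $t$ and $D$ be as in Definition~\ref{def:am}. Let $\lambda:D\to\R$ be measurable with negligible level sets, and put $D_x:=\{y\in D:\lambda(y)>\lambda(x)\}$. Then
$$\int_{D\setminus E}H_s^t[E\cup D_x](x)\,dx\leq\epsilon\,(1+\Per(D)).$$
\end{lemma}

\begin{proof}
With $A:=D\setminus E$, the left-hand side equals
$$L_t(A,E)-L_t(A,E^c\setminus A)+\iint_{A\times A}\sign(\lambda(y)-\lambda(x))\,k_t(x-y)\,dx\,dy.$$
The last integral vanishes by antisymmetry. The rest is $\Per_s^t(E,B)-\Per_s^t(E\cup D,B)$.
\end{proof}

\subsection{Comparison with the linearized equation}

Let $H$ be a half-space with $0\in\partial H$. We say that $E$ is \emph{$a$-trapped near $H$} if the following conditions hold:
\begin{itemize}
\item the origin is a transition point;
\item each $x\in B_3$ with $\operatorname{dist}(x,\partial H)>a$ is inner if $x\in H$, and outer if $x\notin H$;
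\item $\int_{(E\Delta H)\setminus B_1}|y|^{-n-s}\,dy\leq a$.
\end{itemize}

\begin{lemma}\label{lem:improve}
There exist $\vartheta\in(0,1/8)$ and $\hat a>0$ with the following property. Let $E$ be $\epsilon$-almost minimal in $B_4$ and $a$-trapped near $H$, with
\begin{equation}\label{eq:small}
a\leq\hat a,\qquad w\leq a^2,\qquad\eta^{1-s}\leq w^{n+1}.
\end{equation}
Then $E/\vartheta$ is $(a/2)$-trapped near a half-space $H'$ whose normal differs from that of $H$ by at most $Ca$.
\end{lemma}

\begin{proof}
We may assume that $H=\{x_n<0\}$. We write $x=(x',x_n)$, denote by $B'_\rho$ the balls of $\R^{n-1}$, and set $\mathcal C:=B_2'\times(-2,2)\subseteq B_3$. Define $\delta$ by $\delta^{(1-s)/2}=\vartheta^2$. We will choose first $\vartheta$ and then $\hat a$. Notice that $t\leq\epsilon\leq\eta\leq w^{n+1}$.
\smallskip

\emph{Step 1: the barriers.} Let
$$f(y'):=\frac1a\int_{-a}^a\chi_E(y',y_n)\,dy_n-1,\qquad g(x'):=\frac1a\int_{\mathcal C^c}\frac{\chi_E(y)-\chi_H(y)}{|y-(x',0)|^{n+s}}\,dy.$$
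Then $|f|\leq1$. By the third trapping condition, $g$ and each of its derivatives are bounded in $B_1'$, independently of $E$ and $a$. Consider
$$\mathcal LV(x'):=\mathrm{p.v.}\int_{\R^{n-1}}\frac{V(y')-V(x')}{|x'-y'|^{n+s}}\,dy',$$
which is a negative multiple of $(-\Delta)^{\frac{1+s}2}V$. Let $V^\pm$ be the bounded solutions of
$$\mathcal LV^\pm+g=\mp\delta\ \text{ in }B_1',\qquad
V^\pm=\begin{cases}\pm1&\text{in }B'_{1+\delta}\setminus B_1',\\ f&\text{in }B_2'\setminus B'_{1+\delta},\\0&\text{outside }B_2'.\end{cases}$$
We recall the linear theory (see \cite{FR24}). The Poisson kernel of $B_1'$ is
$$c\left(\frac{1-|x'|^2}{|y'|^2-1}\right)^{\frac{1+s}2}|x'-y'|^{1-n}.$$
The operator $\mathcal L$ maps $(1-|x'|^2)_+^{(1+s)/2}$ to a negative constant in $B_1'$, and bounded solutions with smooth right-hand side satisfy interior estimates of every order. Consequently,
\begin{gather}
\|V^\pm\|_{L^\infty}+\|V^\pm\|_{C^2(B'_{3/4})}\leq C,\qquad|V^\pm\mp1|\leq C_\delta(1-|x'|)^{\frac{1+s}2}\ \text{ in }B_1',\label{eq:V1}\\
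0\leq V^+-V^-\leq C\delta^{\frac{1-s}2}=C\vartheta^2\ \text{ in }B'_{1/2}.\label{eq:V2}
\end{gather}

\emph{Step 2: the curvature of the leaves.} Write $V:=V^-$ and set
$$D:=\{|x'|<1,\ -a<x_n<a(V(x')-\delta)\},\qquad\lambda(x):=V(x')-x_n/a.$$
By \eqref{eq:V1}, the projection of $D$ stays at distance $c_\delta>0$ from $\partial B_1'$. Hence $V$ has $C^2$ norm at most $C_\delta$ in the $c_\delta/2$-neighborhood of this projection, and $\Per(D)\leq C$ for small $\hat a$. By \eqref{eq:noise}, the set $\mathcal N:=(\mathcal C\cap\{y_n<-a\})\setminus E$ has measure at most $C\eta$. We claim that
\begin{equation}\label{eq:leaf}
H_s^t[E\cup D_x](x)\geq\delta a-2\int_{\mathcal N}k_t(x-y)\,dy\qquad\text{for all }x\in D.
\end{equation}

Fix $x\in D$ and define a set $G$ as follows. Over $B'_{1+\delta}$, it is the subgraph of $a(V-\lambda(x))$. Over $B_2'\setminus B'_{1+\delta}$, it is $\{y_n\leq-a\}\cup(E\cap\{|y_n|<a\})$. Elsewhere it is $H$. Almost everywhere, we have
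$$\chi_{E\cup D_x}\geq\chi_G+(\chi_E-\chi_H)\chi_{\mathcal C^c}-\chi_{\mathcal N}.$$
Since $|x_n|\leq Ca$, this implies
\begin{equation}\label{eq:leaf2}
H_s^t[E\cup D_x](x)\geq H^t_s[G](x)+2ag(x')-Ca^2-2\int_{\mathcal N}k_t(x-y)\,dy.
\end{equation}
Let $T$ be the half-space tangent to $G$ at $x$. By symmetry,
$$H^t_s[G](x)=2\int(\chi_G-\chi_T)(y)\,k_t(x-y)\,dy.$$
On $G\Delta T$ we have $|y_n-x_n|\leq C_\delta a|y'-x'|$. Moreover, the vertical sections of $G\Delta T$ have length at most $C_\delta a\min\{|y'-x'|^2,|y'-x'|\}$. We can therefore replace $k_t(x-y)$ with $|x'-y'|^{-n-s}$, with an error at most $C_\delta(a^3+at^{1-s})$.

We now integrate in $y_n$. The linear part of $T$ drops out, and we obtain $2a\mathcal L\widetilde V(x')$, where $\widetilde V:=V-\lambda(x)\chi_{B'_{1+\delta}}$. Since $\lambda(x)>0$,
$$\mathcal L\widetilde V(x')\geq\mathcal LV(x')=\delta-g(x').$$
Inserting this in \eqref{eq:leaf2} proves \eqref{eq:leaf} for small $\hat a$.
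\smallskip

\emph{Step 3: comparison.} Since $D\subseteq\{x_n>-a\}$, we have
$$L_t(D,\mathcal N)\leq C\int_{\mathcal N}|y_n+a|^{-s}\,dy\leq C\eta^{1-s}.$$
Lemma~\ref{lem:EL}, together with \eqref{eq:leaf} and \eqref{eq:small}, then gives
$$|D\setminus E|+|\mathcal N|\leq\frac{C(\epsilon+\eta^{1-s})}{\delta a}+C\eta\leq\frac{Ca}\delta\,w^n\leq c_0w^n.$$
Thus every $x\in B_{1/2}$ with $x_n<a(V^-(x')-\delta)-2w$ is inner. The same argument, applied to the reflection of $E^c$, shows that every $x\in B_{1/2}$ with $x_n>a(V^+(x')+\delta)+2w$ is outer.

The origin is a transition point, so $|V(0)|\leq C\vartheta^2$ by \eqref{eq:V2}. Let $H':=\{x_n<a\nabla V(0)\cdot x'\}$. By Taylor's formula, every $x\in B_{1/2}$ with
$$\operatorname{dist}(x,\partial H')>Ca(|x'|^2+\vartheta^2)$$
is inner if $x\in H'$, and outer otherwise. In $B_{3\vartheta}$ this threshold is less than $a\vartheta/2$, if $\vartheta$ is small.

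It remains to check the tail. We use the last property in $B_{1/2}$, and the hypothesis outside $B_{1/2}$. Recalling \eqref{eq:noise}, and that $H\Delta H'$ is a double wedge of angle at most $Ca$, we get
$$\vartheta^s\int_{(E\Delta H')\setminus B_\vartheta}\frac{dy}{|y|^{n+s}}\leq C\vartheta^s\Big(a\int_0^1\rho^{-s}\,d\rho+\eta\vartheta^{-n-s}+a\Big)\leq C\vartheta^sa+C\vartheta^{-n}a^2.$$
This is at most $a/2$ if $\vartheta$, and then $\hat a$, are small.
\end{proof}

\subsection{Proof of the decay of flatness (Proposition~\ref{prop:decay})}

Set
$$w:=\epsilon^{\frac{1-s}{2n+1}},\qquad\zeta:=a^{\frac{1-s}{4n+2}}\geq\sqrt w,\qquad\rho_0:=\sqrt\zeta.$$
Then $\eta^{1-s}\leq w^{n+1}$, and this inequality persists when we zoom in.

For small $\bar a$, we have $a\leq c_0\zeta^n$, $w\leq\zeta/2$ and $C\epsilon\leq c_0w^n$. By Lemma~\ref{lem:density} at radius $\zeta$, the points of $B_{1/2}$ at distance larger than $\zeta$ from $\partial H_\omega$ are inner in $H_\omega$ and outer in its complement. By connectedness, there is a transition point $q\in\R e_n$ with $|q|\leq C\zeta$.

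The tail of $(E-q)/\rho_0$ relative to $H_\omega$ is at most $a\rho_0^{-n}+C\zeta/\rho_0+C\rho_0^s$. So this set is $a'$-trapped near $H_\omega$, with $a':=C\rho_0^s$.

We apply Lemma~\ref{lem:improve} repeatedly, at the radii $\rho_k:=\vartheta^k\rho_0$ and with flatness $2^{-k}a'\geq\rho_k$. Condition \eqref{eq:small} holds as long as $\rho_k^3\geq w$. The normals change by at most $Ca'$ in total. Define $\theta$ by $\vartheta^\theta=1/2$. By \eqref{eq:noise}, for $\rho\in[w^{1/3},\rho_0]$ and a suitable $\omega'$,
$$|(E\Delta(q+H_{\omega'}))\cap B_\rho(q)|\leq Ca'(\rho/\rho_0)^\theta\rho^n.$$
For $\rho\in[\rho_0,1/2]$ and $\omega'=\omega$, the left-hand side is at most $a+C\zeta\rho^{n-1}\leq Ca'\rho^n$. In both cases it is at most $C\rho_0^{s-\kappa}\rho^{n+\kappa}$, provided that $\kappa\leq\theta$. Since $\rho_0$ is a fixed power of $a$ and $w$ is a fixed power of $\epsilon$, the result follows for small $\kappa$.\qed

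\section{Large-scale regularity of interfaces (Theorem~\ref{th:reg})}\label{sec:reg}

We may assume that $\delta$ is small. Let $\rho_0:=M$ and $\rho_{j+1}:=\rho_j^{1-\gamma\kappa}$. We call \emph{candidates} the points $p\in p_0+2\Z e_n$ with $|p-p_0|\leq M/16$.

\subsection{The exceptional event}

At small scales there are too many candidates for a union bound. We therefore retain only those that appear, from far away, to lie on the interface. A candidate $p$ is \emph{$j$-relevant} if, for both signs,
$$\pm\int_{B_{k/(2\sqrt n)}(p\pm ke_n)}\sigma>0\qquad\text{for all integers }k\in[4\rho_j^2,M/16].$$
This condition may be empty, and it depends only on the spins outside $B_{\rho_j^2}(p)$. Two $j$-relevant candidates are at distance less than $8\rho_j^2$, since otherwise the integral around their midpoint would have both signs. So, for every $\sigma$, there are at most $C\rho_j^2$ of them. By Proposition~\ref{prop:am},
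$$\sum_p\mu\big(p\text{ is $j$-relevant and }\mathcal A(p,\rho_j)\text{ fails}\big)\leq C\rho_j^2e^{-\rho_j}.$$
If $\rho_*$ is large, the following thus holds outside an event of probability at most $\delta$:
\begin{equation}\label{eq:good}
\mathcal A(p,\rho_j)\text{ occurs whenever $\rho_j\geq\rho_*$ and $p$ is $j$-relevant.}
\end{equation}

\subsection{Proof of Theorem~\ref{th:reg}}

Assume \eqref{eq:good} and the initial flatness. Put
$$a_{j+1}:=C\rho_j^{-\gamma\kappa^2},\qquad b_j:=(a_j+\rho_j^{-\gamma})^\kappa,\qquad\Sigma:=\sum_{\rho_j\geq\rho_*}b_j.$$
We can make $\Sigma$ as small as we wish, uniformly in $M$, by choosing $a_0$ small and $\rho_*$ large.

Starting from $p_0$ and $\omega_0:=\nu$, we construct $j$-relevant candidates $p_j$ and unit vectors $\omega_j$ such that $\sigma$ is $a_j$-flat in $B_{\rho_j}(p_j)$ in direction $\omega_j$.

Suppose that $p_j$ and $\omega_j$ are given and $\rho_j\geq\rho_*$. Let $E$ be the set provided by $\mathcal A(p_j,\rho_j)$. Using the two half-balls as convex test sets, we find
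$$|(E\Delta H_{\omega_j})\cap B_1|\leq C(a_j+\rho_j^{-\gamma}).$$
We apply Proposition~\ref{prop:decay}, and let $p_{j+1}$ be a point of $p_0+2\Z e_n$ closest to $p_j+\rho_jq$. Then $|p_{j+1}-p_j|\leq Cb_j\rho_j$. For each $\rho\in[\rho_{j+1},\rho_j/4]$ there is $\omega'$ with $|\omega'-\omega_j|\leq Cb_j$ and
\begin{equation}\label{eq:step}
d_{p_{j+1},\rho}(\sigma,p_{j+1}+H_{\omega'})\leq Cb_j\Big(\frac\rho{\rho_j}\Big)^\kappa+\rho_j^{-\gamma}\Big(\frac{\rho_j}\rho\Big)^n+\frac C\rho\leq Cb_j\Big(\frac\rho{\rho_j}\Big)^\kappa,
\end{equation}
where we used $\kappa\leq\frac1{2n}$. The choice $\rho=\rho_{j+1}$ defines $\omega_{j+1}$ and gives $a_{j+1}$-flatness.

Now let $k:=j+1$. Summing the increments, we get $|\omega_k-\nu|\leq C\Sigma$ and $|p_k-p_i|\leq C\Sigma\rho_i$ for $i\leq k$. In particular, $p_k$ is a candidate, and $\omega_k$ is admissible in Proposition~\ref{prop:decay}.

Let $i<k$ and $\rho\in[\rho_{i+1}/8,\rho_i/8]$. Then $B_\rho(p_k)\subseteq B_{\rho'}(p_{i+1})$, with $\rho':=\max\{2\rho,\rho_{i+1}\}\leq8\rho$. Applying \eqref{eq:step} with index $i$ and radius $\rho'$, we conclude that
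\begin{equation}\label{eq:allscales}
\sigma\text{ is $C\Sigma$-flat in $B_\rho(p_k)$ in direction $\nu$, for all }\rho\in[\rho_k/8,M/8].
\end{equation}
For small $\Sigma$, this implies that $p_k$ is $k$-relevant, so the induction continues. We stop at the first $k$ with $\rho_k<\rho_*$. By \eqref{eq:allscales}, the point $p:=p_k$ has the required properties.\qed

\section{Localization of the interface}\label{sec:loc}

In this section $\nu$ is a unit vector parallel to an integer vector, with $\nu_n\geq n^{-1/2}$. For large $M$, we consider the plane and the $M$-admissible field
$$\Pi:=\{(x-e_n/2)\cdot\nu=0\},\qquad h(x):=M^{-2}\,(x-e_n/2)\cdot\nu.$$
We will construct a Gibbs measure $\mu_M$ with field $h$, and prove that its interface has bounded width as the field is removed.

\begin{prop}[Localization]\label{prop:loc}
For every $\epsilon\in(0,m_*)$ there is $W$, depending only on $n$, $s$, $\beta$ and $\epsilon$, such that for all large $M$
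$$\pm\mu_M(\sigma_x)\geq m_*-\epsilon\qquad\text{whenever }\pm x\cdot\nu\geq W.$$
\end{prop}

\subsection{Interfaces in a weak field}\label{sec:weak}

Let $\Gamma:=\Z^n\cap\nu^\perp$. For a positive integer $L$, consider the cylinder $\Z^n/L\Gamma$ with couplings $J_L(x):=\sum_{k\in L\Gamma}J(x+k)$ and field $h$.

Given all other spins, the probability that $\sigma_xh(x)<0$ is at most $Ce^{-2|h(x)|}$, which is summable over the cylinder. So every Gibbs measure is supported on one countable class of configurations, any two of which differ at finitely many sites. The Gibbs property fixes the ratios of their probabilities. Hence the Gibbs measure is unique, and we call it $\mu_L[h]$. The same holds for bounded perturbations of $h$.

By uniqueness, $\mu_L[h]$ is the limit of the finite-volume measures with any boundary condition, including the free one. It is thus increasing in $h$, and covariant under translations. We let $\mu_M$ be a subsequential limit, as $L\to+\infty$, of the periodic extensions of $\mu_L[h]$. It is a Gibbs measure on $\Z^n$ with field $h$.

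\begin{lemma}\label{lem:muM}
The measure $\mu_M$ has the following properties.
\begin{enumerate}[(a)]
\item It satisfies property (i) of Theorem~\ref{th:main}. Moreover, $\mu_M(\sigma_{e_n-x})=-\mu_M(\sigma_x)$ and $h(x)\mu_M(\sigma_x)\geq0$.
\item Increasing functions remain non-negatively correlated if $\mu_M$ is reweighted by
$$\exp\Big(\sum_xf_x\sigma_x-\sum_{\{x,y\}}J'_{xy}\sigma_x\sigma_y\Big),$$
where the sums are finite and $0\leq J'_{xy}\leq J(x-y)$.
\item For every box $Q$ with sides at most $4M$, we have $\mu_M(|S_Q-\mu_M(S_Q)|)\leq CM^{n-1}$.
\item Let $p_0\in\Z^n\cap B_{M/2}$ with $\operatorname{dist}(p_0,\Pi)\leq1$. Then $\mu_M\big(d_{p_0,M}(\sigma,p_0+H_\nu)\big)\to0$ as $M\to+\infty$, uniformly in $p_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to prove (a), (b) and (c) for $\mu:=\mu_L[h]$ with $L$ large.

Property (i) holds because $h(\cdot+k)\geq h$ when $k\cdot\nu\geq0$. The antisymmetry comes from $h(e_n-x)=-h(x)$. Together, these two facts give the sign of $\mu(\sigma_x)$. Claim (b) is the FKG inequality, since the reweighted model is ferromagnetic.

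For (c), let $\lambda:=M^{-2}\nu_n$, so that $h+\lambda\chi_Q\leq h(\cdot+e_n)$. By convexity of the logarithmic moment generating function,
$$\frac1\lambda\log\mu\big(e^{\lambda S_Q}\big)\leq\mu_L[h+\lambda\chi_Q](S_Q)\leq\mu(S_{Q+e_n})\leq\mu(S_Q)+CM^{n-1}.$$
Hence the positive part of $S_Q-\mu(S_Q)$ has mean at most $CM^{n-1}+1/\lambda$. The negative part has the same mean, and $1/\lambda\leq CM^{n-1}$ as $n\geq3$.

For (d), let $R\in[2M,4M)$ and $\theta\in(0,1)$ be powers of $2$. Tile $Q_R$ by cubes $Q$ of side $\theta R$. If $Q$ lies in $\{\pm h>0\}$, then $\pm\mu_M(u_Q)\geq0$, and so
$$|u_Q\mp m_*|\leq\big||u_Q|-m_*\big|+2|u_Q-\mu_M(u_Q)|.$$
The cubes within distance $1$ of $\Pi$, or meeting the boundary of a given convex set, form a fraction at most $C\theta$ of the total. By Lemma~\ref{lem:phases} and (c), the expectation in (d) is at most
$$C\big(\theta^{s/4}+|m_R-m_*|+\theta^{-n}/M\big).$$
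We let $M\to+\infty$ and then $\theta\to0$.
\end{proof}

\subsection{Tracking the interface}

Set $\mathsf n:=6(n+1)$, and let $\ell_1$ be the largest power of $2$ with $16\mathsf n\ell_1\leq M$. Below, $\ell$ ranges over the powers of $2$ in $[1,\ell_1]$. For each dyadic cube $Q$ of side $\ell$, we define the measurement
$$Y_Q:=u_Q+\tau_\ell\,\xi_Q,\qquad\tau_\ell:=C_0\,\ell^{-\frac{n-s}2}.$$
Here $\sigma$ has law $\mu_M$, the $\xi_Q$ are standard Gaussians, independent of each other and of $\sigma$, and $C_0$ is a large constant. We write $\Ex$ for the joint expectation.

To each dyadic cube $I\subseteq I_1:=[0,\ell_1)^{n-1}$ of side $\ell$ we attach a random height $z(I)\in\ell\Z$ and the \emph{window}
$$\mathcal W(I):=I\times[z(I)-\mathsf n\ell,\,z(I)+\mathsf n\ell),$$
which consists of $2\mathsf n$ dyadic cubes of side $\ell$. We start with $z(I_1):=0$. Given $z(I)$, let $z^*$ be the height of the bottom face of the lowest cube of $\mathcal W(I)$ with $Y_Q>0$. If there is none, let $z^*:=z(I)$. For each child $I'$ of $I$, we let $z(I')$ be the point of $[z(I)-\mathsf n\ell/2,z(I)+\mathsf n\ell/2]$ closest to $z^*$.

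Let $U_\ell$ be the union of the windows at scale $\ell$. By construction,
\begin{equation}\label{eq:U}
U_{\ell/2}\subseteq U_\ell\qquad\text{and}\qquad|U_\ell|=2\mathsf n\,\ell\,\ell_1^{n-1}.
\end{equation}
We also make a preliminary measurement $Y_0:=u_{U_{\ell_1}}+\tau_{\ell_1}\xi_0$, with a further independent Gaussian $\xi_0$. Let $\F_{2\ell_1}$ be generated by $Y_0$, and put $U_{2\ell_1}:=U_{\ell_1}$. Let $\F_\ell$ be generated by $\F_{2\ell}$ and by the $Y_Q$ with $Q\subseteq U_\ell$ of side $\ell$. Notice that $U_\ell$ is $\F_{2\ell}$-measurable.

\begin{lemma}\label{lem:track}
For every $\ell$, with the sum taken over dyadic cubes of side $\ell$,
$$\Ex\sum_{Q\subseteq U_\ell}|u_Q-\mu_M(u_Q)|\leq\frac C\ell\Big(\frac{\ell_1}\ell\Big)^{n-1}.$$
\end{lemma}

\begin{proof}
By Bayes' formula, the law of $\sigma$ given $\F_\ell$ is $\mu_M$ reweighted by the Gaussian likelihoods of the measurements made so far. A measurement at scale $\ell'$ adds a field, and lowers the couplings inside the measured set by at most $C_0^{-2}(\ell')^{-n-s}$. A pair $\{x,y\}$ is affected only at scales $\ell'\geq c|x-y|$. So, for large $C_0$, its coupling is lowered by at most $J(x-y)$ in total. By Lemma~\ref{lem:muM}(b), all these conditional laws satisfy the FKG inequality.

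Let $m^\ell_x:=\Ex(\sigma_x\mid\F_\ell)$. We estimate how it changes with $\ell$.
\smallskip

\emph{The preliminary measurement.} By FKG, all the $m_x^{2\ell_1}$ are non-decreasing functions of the single variable $Y_0$. If $Y_0$ is replaced by an independent copy, they therefore all move in the same direction. With $S:=S_{U_{\ell_1}}$, Jensen's inequality and Lemma~\ref{lem:muM}(c) give
\begin{equation}\label{eq:first}
\Ex\sum_{x\in U_{\ell_1}}|m_x^{2\ell_1}-\mu_M(\sigma_x)|\leq2\,\Ex|S-\Ex S|\leq C\ell_1^{n-1}.
\end{equation}

\emph{The measurements at scale $\ell$.} We condition on $\F_{2\ell}$ and fix $x$. The sign of $m^\ell_x-m_x^{2\ell}$ is a function $F$ of the vector $(Y_Q)_{Q\subseteq U_\ell}$. Let $\Phi(v)$ be the Gaussian average of $F(v+\tau_\ell\xi)$. Since $|F|\leq1$, each partial derivative of $\Phi$ is bounded by $1/\tau_\ell$. Hence
$$\tau_\ell^{-1}\sum_{Q\subseteq U_\ell}u_Q-\Phi\big((u_Q)_Q\big)$$
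is an increasing function of $\sigma$. By FKG,
$$\Ex\big(|m^\ell_x-m^{2\ell}_x|\bigm|\F_{2\ell}\big)=\Cov\big(\sigma_x,\Phi((u_Q)_Q)\bigm|\F_{2\ell}\big)\leq\frac{\Cov(\sigma_x,S_{U_\ell}\mid\F_{2\ell})}{\tau_\ell\,\ell^n}.$$
We sum over $x\in U_\ell$. All conditional covariances between spins are non-negative, so we may enlarge $U_\ell$ to $U_{2\ell}$ on the right. This gives
$$\Ex\sum_{x\in U_\ell}|m_x^\ell-m_x^{2\ell}|\leq\frac{\Ex\Var(S_{U_{2\ell}}\mid\F_{2\ell})}{\tau_\ell\,\ell^n}.$$
The previous round of measurements provides an $\F_{2\ell}$-measurable estimator of $S_{U_{2\ell}}$. It is $(2\ell)^n\sum Y_Q$, summed over the cubes of side $2\ell$ in $U_{2\ell}$, or $|U_{\ell_1}|Y_0$ if $\ell=\ell_1$. Its mean square error is at most $C\tau_\ell^2\ell^n|U_{2\ell}|$, and that of the conditional expectation is not larger. By \eqref{eq:U},
\begin{equation}\label{eq:increment}
\Ex\sum_{x\in U_\ell}|m_x^\ell-m_x^{2\ell}|\leq C\tau_\ell|U_{2\ell}|\leq C\,\ell_1^{n-1}\,\ell^{-\frac{n-2-s}2}.
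\end{equation}

\emph{Conclusion.} Since $n-2-s>0$, the bounds \eqref{eq:increment} are summable over dyadic scales. The sets $U_\ell$ are nested, so \eqref{eq:first} and \eqref{eq:increment} yield
$$\Ex\sum_{x\in U_\ell}|m^\ell_x-\mu_M(\sigma_x)|\leq C\ell_1^{n-1}.$$
Dividing by $\ell^n$, we get the claim with $\Ex(u_Q\mid\F_\ell)$ in place of $u_Q$. Finally, comparing with the estimators $Y_Q$ and using the Cauchy-Schwarz inequality,
$$\Ex\sum_{Q\subseteq U_\ell}|u_Q-\Ex(u_Q\mid\F_\ell)|\leq2\mathsf n\,(\ell_1/\ell)^{n-1}\tau_\ell.$$
As $\tau_\ell\leq C_0/\ell$, the proof is complete.
\end{proof}

Lemma~\ref{lem:track} holds wherever the windows are. The regularity theory shows that they do not lose the interface.

\begin{lemma}\label{lem:success}
For every $\epsilon\in(0,m_*)$ there is $\bar\ell$, depending only on $n$, $s$, $\beta$ and $\epsilon$, such that the following holds for large $M$. Let $I_*\subseteq I_1$ be a dyadic cube of side $\ell_*\geq\bar\ell$. Then, with probability at least $1/2$, the window $\mathcal W(I_*)$ contains dyadic cubes $Q_\pm$ of side $\ell_*$ with $\pm u_{Q_\pm}\geq m_*-\epsilon/2$.
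\end{lemma}

\begin{proof}
Fix a vertical lattice line through $I_*$, and a site $p_0$ on it within distance $1$ of $\Pi$. Then $|p_0\cdot e_n|\leq n\ell_1+2$ and $p_0\in B_{M/2}$. Let $\delta:=(2\mathsf n)^{-n}\epsilon/2$. If $\bar\ell$ and $M$ are large, the following two properties hold simultaneously with probability at least $1/2$.
\begin{itemize}
\item There is a point $p$ as in Theorem~\ref{th:reg}, and $\rho_*\leq\bar\ell$. This follows from that theorem and Lemma~\ref{lem:muM}(d).
\item For every dyadic $I\supseteq I_*$, of side $\ell$, all the cubes of $\mathcal W(I)$ satisfy $\tau_\ell|\xi_Q|<m_*/2$. Indeed, the window is independent of these $\xi_Q$, so the failure probability at scale $\ell$ is at most $C\exp(-c\ell^{n-s})$.
\end{itemize}
On this event, we show by induction that
\begin{equation}\label{eq:follow}
|z(I)-p\cdot e_n|\leq2(n+1)\ell\qquad\text{for every dyadic $I\supseteq I_*$, of side $\ell$}.
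\end{equation}
This holds for $I_1$, because $\delta M\leq\ell_1$.

If it holds for $I$, then $\mathcal W(I)\subseteq B_{2\mathsf n\ell}(p)$, where $\sigma$ is $\delta$-flat. Since $\nu_n\geq n^{-1/2}$, the cubes of $\mathcal W(I)$ above the height $p\cdot e_n+n\ell$ lie in $p+H_\nu$. They therefore satisfy $u_Q\geq m_*-\epsilon/2$ and $Y_Q>0$. Likewise, those below $p\cdot e_n-n\ell$ satisfy $u_Q\leq-m_*+\epsilon/2$ and $Y_Q<0$. The window contains cubes of both kinds.

It follows that $|z^*-p\cdot e_n|\leq(n+1)\ell$, and hence $|z^*-z(I)|\leq\mathsf n\ell/2$. So the children of $I$ receive the height $z^*$, which proves \eqref{eq:follow} at the next scale. For $I=I_*$, the two kinds of cubes provide $Q_\pm$.
\end{proof}

\subsection{Proof of localization (Proposition~\ref{prop:loc})}

Fix a power of two $\ell_*\geq\bar\ell$, and take $M$ large. There are $(\ell_1/\ell_*)^{n-1}$ windows at scale $\ell_*$. By Lemma~\ref{lem:track}, some $I_*$ satisfies
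$$\Ex\sum_{Q\subseteq\mathcal W(I_*)}|u_Q-\mu_M(u_Q)|\leq C/\ell_*.$$
By Markov's inequality and Lemma~\ref{lem:success}, there is an outcome for which this sum is at most $3C/\ell_*$ and the cubes $Q_\pm$ exist. We choose $\ell_*$ so that $3C/\ell_*\leq\epsilon/2$. Then $\pm\mu_M(u_{Q_\pm})\geq m_*-\epsilon$, so there are sites $x_\pm$ with
$$|x_+-x_-|\leq C\ell_*\qquad\text{and}\qquad\pm\mu_M(\sigma_{x_\pm})\geq m_*-\epsilon>0.$$
By Lemma~\ref{lem:muM}(a), these sites lie on opposite sides of $\Pi$, hence within distance $C\ell_*$ of it. By the same lemma, $\mu_M(\sigma_x)$ is a non-decreasing function of $x\cdot\nu$. The result follows with $W:=C\ell_*+1$.\qed

\section{Planelike states and absence of roughening}\label{sec:end}

\subsection{Proof of Theorem~\ref{th:main}}

Suppose first that $\nu$ is parallel to an integer vector. Up to a symmetry of the lattice, $\nu_n\geq n^{-1/2}$. Let $\mu_\nu$ be a subsequential limit of $\mu_M$ as $M\to+\infty$. The fields tend to zero at each site, so $\mu_\nu$ is a Gibbs measure. Properties (i) and (ii) follow from Lemma~\ref{lem:muM}(a) and Proposition~\ref{prop:loc}.

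A general $\nu$ belongs to the subspace $(\Z^n\cap\nu^\perp)^\perp$, in which rational directions are dense. Choose rational directions $\nu_j\to\nu$ in this subspace. Each $k\in\Z^n$ with $k\cdot\nu\geq0$ satisfies $k\cdot\nu_j\geq0$ for large $j$. Since $W$ does not depend on the direction, any subsequential limit of $\mu_{\nu_j}$ satisfies (i) and (ii), with $W+1$ in place of $W$.\qed

\subsection{Proof of Corollary~\ref{cor:extremal}}

We couple $\sigma^-\leq\sigma\leq\sigma^+$, with laws $\mu^-$, $\mu_\nu$ and $\mu^+$. By (ii), the mean of $|\sigma_x-\sigma_x^\pm|$ is at most $\epsilon$ when $\pm x\cdot\nu\geq W$. By the ergodic theorem, $\sigma^\pm(R\,\cdot)$ converges weakly to $\pm m_*$, in probability. Hence, in a metric for the weak-$*$ topology of the unit ball of $L^\infty$, the functions $\sigma(R\,\cdot)$ converge to $m_*\sign(x\cdot\nu)$ in probability, uniformly in $\nu$.

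By the Borel-Cantelli lemma, the convergence is almost sure along a sequence $R_j$ independent of $\nu$. It then holds for almost every component in the extremal decomposition of $\mu_\nu$. The limit is not constant, determines $\nu$, and is unchanged when $\sigma$ is translated. This gives the last assertion.\qed

\subsection{Proof of Theorem~\ref{th:rough}}

We take $\nu=e_n$ in Section~\ref{sec:weak}, and use the following inequality, recalled in Appendix~\ref{app:refl}.

\begin{lemma}\label{lem:refl}
Let $\Lambda$ be a finite subset of the cylinder, symmetric with respect to $\{x_n=1/2\}$, and let $x_n\geq1$. Fixing $\sigma_y=\sign(y_n-1/2)$ for all $y\notin\Lambda$ does not decrease the expectation of $\sigma_x$ under $\mu_L[h]$.
\end{lemma}

We keep $\Lambda$ fixed, and let first $L$ and then $M$ tend to infinity along the subsequences that define $\mu_{e_n}$. The measures with fixed exterior spins converge to $\mu^{\rm Dob}_\Lambda$. Therefore $\mu_\Lambda^{\rm Dob}(\sigma_x)\geq\mu_{e_n}(\sigma_x)$ for $x_n\geq1$. Theorem~\ref{th:main}(ii) gives the claim in the upper half-space, and antisymmetry gives it in the lower one.\qed

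\appendix

\section{Proof of the single-block estimate (Lemma~\ref{lem:LY})}\label{app:LY}

Let $\sigma$ have law $\pi$, and set $y_B:=u_B+\xi_B/\sqrt\alpha$, with independent standard Gaussians $\xi_B$. The density of $y\in\R^N$ is proportional to $e^{-\alpha|y|^2/2}Z(y)$, where
$$Z(y):=\sum_\sigma\exp\Big(\mathcal H_0(\sigma)+\alpha\sum_By_Bu_B\Big).$$
We denote the corresponding expectation by $\langle\cdot\rangle_y$, write $\mathbf 1:=(1,\dots,1)$, and define
$$P(\lambda):=\frac1{\alpha N}\log\frac{Z(\lambda\mathbf 1)}{Z(0)},\qquad\Psi(\lambda):=\frac{\lambda^2}2-P(\lambda).$$
Since $\mathcal H_0$ is invariant under translations by $r\Z^n$ modulo $b\Z^n$, we have $P'(\lambda)=\langle u_B\rangle_{\lambda\mathbf 1}$ for every cell $B$.
\smallskip

\emph{Step 1: reduction to constant fields.} By Griffiths' inequalities, $Z(y)$ does not decrease when each $y_B$ is replaced by $|y_B|$. Moreover, for $y\geq0$ and almost every $\lambda>0$,
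$$\frac d{d\lambda}\log Z(y\wedge\lambda\mathbf 1)=\alpha\sum_{y_B>\lambda}\langle u_B\rangle_{y\wedge\lambda\mathbf 1}\leq\alpha\,\#\{B:y_B>\lambda\}\,P'(\lambda).$$
Integrating in $\lambda$, we obtain
\begin{equation}\label{eq:Zupper}
e^{-\alpha|y|^2/2}Z(y)\leq Z(0)\exp\Big(-\alpha\sum_B\Psi(y_B)\Big)\qquad\text{for all }y\in\R^N.
\end{equation}

\emph{Step 2: non-degeneracy of $\Psi$.} The function $\lambda\mapsto Z(\lambda\mathbf 1)$ is even and entire of exponential type. By the Lee-Yang theorem, its zeros $\pm i\theta_j$ are purely imaginary. As in \cite{New75}, Hadamard's theorem gives $Z(\lambda\mathbf 1)=Z(0)\prod_j(1+\lambda^2/\theta_j^2)$. Hence
$$\phi(v):=\frac{P'(\sqrt v)}{\sqrt v}=\frac2{\alpha N}\sum_j\frac1{v+\theta_j^2}$$
is decreasing and convex. Also, $\phi(v)\leq v^{-1/2}$, since $|P'|\leq1$. If $\phi(v)\geq1/2$, then $v\leq4$, and convexity gives
$$-\phi'(v)\geq\frac{\phi(v)-\phi(16)}{16}\geq\frac1{64}.$$
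Define $m\in[0,1]$ by $\phi(m^2)=1$ if $\phi(0)>1$, and by $m:=0$ otherwise. Then $\frac d{dv}\Psi(\sqrt v)=\frac12(1-\phi(v))$ has the sign of $v-m^2$, and its modulus is at least $c\min\{1,|v-m^2|\}$. Therefore
\begin{equation}\label{eq:well}
\Psi(\lambda)-\Psi(m)\geq c\min\big\{(\lambda^2-m^2)^2,\,|\lambda^2-m^2|\big\}.
\end{equation}

\emph{Step 3: conclusion.} On the cube $\mathcal Q:=[m,m+1/\alpha]^N$ we have $Z(y)\geq Z(m\mathbf 1)$, and so
$$e^{-\alpha|y|^2/2}Z(y)\geq C^{-N}Z(0)\,e^{-\alpha N\Psi(m)}.$$
Combining this with \eqref{eq:Zupper} and \eqref{eq:well}, we find
\begin{equation}\label{eq:ybounds}
\Ex\exp\Big(\frac\alpha2\sum_B\big(\Psi(y_B)-\Psi(m)\big)\Big)\leq(C\alpha)^N,\qquad\mathbb P(y\in\mathcal Q)\geq(C\alpha)^{-N}.
\end{equation}
Since $|u_B|\leq1$, treating the cases $|y_B|\leq2$ and $|y_B|>2$ separately, we deduce from \eqref{eq:well} that
$$c\alpha(u_B^2-m^2)^2\leq\frac\alpha4\big(\Psi(y_B)-\Psi(m)\big)+\frac{\xi_B^2}8.$$
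The first claim of the lemma follows from \eqref{eq:ybounds} and the Cauchy-Schwarz inequality.

For large $C'$, the event $\sum_B\xi_B^2>C'N\log\alpha$ has probability at most $2^{N/2}\alpha^{-C'N/4}\leq\frac12\mathbb P(y\in\mathcal Q)$. On its complement, $y\in\mathcal Q$ implies $\sum_B(u_B-m)^2\leq CN\alpha^{-1}\log\alpha$. This proves the second claim for one sign. The other follows from the symmetry $\sigma\mapsto-\sigma$.\qed

\section{Proof of the reflection inequality (Lemma~\ref{lem:refl})}\label{app:refl}

The lemma is an instance of Lebowitz's inequalities for duplicated variables \cite{Leb74}, in the form used in \cite{vB75,MMS77}. We include a short proof.

It suffices to work in a large symmetric finite volume with free boundary condition. Let $\bar x$ be the mirror image of $x$. For $x_n\geq1$, set
$$v_x:=\frac{\sigma_x-\sigma_{\bar x}}2,\qquad w_x:=\frac{\sigma_x+\sigma_{\bar x}}2,\qquad A:=\{x:v_x\neq0\}.$$
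By antisymmetry, $\sigma_x$ and $v_x$ have the same mean. Fixing the spins outside $\Lambda$ amounts to sending the field acting on $v_y$ to $+\infty$, for $y\notin\Lambda$. It is thus enough to show that $\Cov(v_x,v_y)\geq0$ for arbitrary non-negative fields on $v$.

Given $A$, the variables $v$ on $A$ and $w$ on $A^c$ are independent Ising models. Their couplings are $2(J_L(x-y)-J_L(x-\bar y))\geq0$ and $2(J_L(x-y)+J_L(x-\bar y))$, respectively, and their fields are non-negative. The weight of $A$ is the product of the two partition functions and of a factor $\prod_{x\in A}c_x$, with $c_x>0$.

Adding a site to either model multiplies its partition function by twice the mean of the hyperbolic cosine of the local field. By Griffiths' inequalities, this factor increases with the set. Hence the law of $A$ satisfies the FKG lattice condition. Again by Griffiths' inequalities, $\Ex(v_x\mid A)$ is increasing in $A$, and $\Cov(v_x,v_y\mid A)\geq0$. The law of total covariance gives $\Cov(v_x,v_y)\geq0$.\qed

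\end{document}
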